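\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cJ{\mathcal J}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cW{\mathcal W}\def\cX{\mathcal X}
\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\T{\mathbb T}
\def\d{\mathrm d}\def\eps{\epsilon}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\osc}{osc}
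\DeclareMathOperator{\Law}{Law}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{Sharp metastable transition times for McKean--Vlasov\\ particle systems without gradient structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ diffusions on the torus in mean-field interaction through a general smooth kernel. We determine the time needed by their empirical measure to escape from a stable invariant measure of the McKean--Vlasov equation. When the escape takes place through hyperbolic saddles, this time is asymptotically exponential, with rate $C N^{\alpha}(\log N)^{\beta}e^{-NV_*}$. Here $V_*$ is the quasipotential barrier, $\alpha\geq0$ is rational and $\beta\geq0$ is an integer. We assume neither reversibility, nor smoothness of the quasipotential, nor uniqueness or non-degeneracy of the optimal paths. If these paths are non-degenerate, then $\alpha=\beta=0$ and we obtain an Eyring--Kramers formula for $C$. Otherwise $\alpha\geq1/4$, and this occurs for an explicit trigonometric kernel.
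\end{abstract}

\section{Introduction}
This paper concerns the McKean--Vlasov equation on $\T^d=(\R/2\pi\mathbb Z)^d$
\begin{equation}\label{MV}
\d X_t=F[\mu_t](X_t)\,\d t+\sqrt2\,\d B_t,\qquad \mu_t=\Law(X_t),\qquad F[\mu](x):=\int F(x,y)\,\mu(\d y),
\end{equation}
together with the particle system of which it is the limit,
\begin{equation}\label{PS}
\d X^{i,N}_t=F[\mu^N_t](X^{i,N}_t)\,\d t+\sqrt2\,\d B^i_t,\qquad \mu^N_t=\frac1N\sum_{i=1}^N\delta_{X^{i,N}_t}.
\end{equation}
The $B^i$ are independent Brownian motions and $F\in C^\infty(\T^d\times\T^d;\R^d)$. An external drift can be included in $F$, and any noise intensity is brought to $\sqrt2$ by a change of time.

The system \eqref{PS} is ergodic for each $N$, while \eqref{MV} may have several stable invariant measures. For large $N$, the empirical measure should stay near one of them for a long time and then move abruptly to another. Dawson and G\"artner \cite{DG86} called this tunnelling. Cormier \cite{Cor} gave a spectral criterion for local stability that requires no gradient structure. He singled out the quantitative description of the corresponding metastable states of the particle system as an open problem.

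Most results on this problem concern gradient interactions, for which the particle system is reversible with respect to an explicit Gibbs measure. For quadratic interactions, Bashiri and Menz \cite{BM} obtained estimates of Eyring--Kramers type, sharp at low temperature, and Monmarch\'e \cite{Mon} proved that exit times are exponentially large and approximately exponentially distributed. Banerjee \cite{Ban} identified the exponential order of the transition times for general even potentials on the circle. Without gradient structure, Chan-Ashing and Cormier \cite{CC} proved on $\R^d$ that linear stability implies confinement up to a time $e^{cN}$, for some $c>0$. We address the following question.

\medskip
\textit{For a general kernel, what is the lifetime of a stable invariant measure in the particle system, up to a factor $1+o(1)$?}
\medskip

The analogous question is delicate even for small-noise diffusions in a fixed finite dimension. The answer is the Eyring--Kramers formula when the invariant measure is of Gibbs form \cite{BEGK,LS}. A formula for non-Gibbsian diffusions was derived formally by Bouchet and Reygner \cite{BR}. Nectoux \cite{Nec} has just proved it for drifts $-\nabla f+\ell$ with $f$ smooth and $\ell\cdot\nabla f=0$, which is a smoothness assumption on the quasipotential. Maier and Stein \cite{MS} predicted anomalous prefactors when the optimal escape path bifurcates. Formal expressions of prefactors by Riccati equations, with or without symmetries, are given in \cite{GSV,SGG}. For \eqref{PS} the dimension grows with $N$, the invariant measure is unknown, and the optimal paths cannot be computed. We therefore want a result that makes no assumption on these paths.

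Our approach uses only the backward Kolmogorov equation. Near a saddle, we build sub- and supersolutions in the form of error functions, adapting the ansatz of \cite{BEGK,BLM} to the space of measures. They reduce the escape rate to an expectation $\E[a(\mu^N_T)e^{N\Phi(\mu^N_T)}]$ at a very large time $T$. We evaluate it by solving a Hamilton--Jacobi equation in a tube around each optimal path. On bounded time intervals and for non-degenerate paths this is a known method; see \cite{FJ}, and \cite{CS} for the regularity of mean-field value functions. Here the tube has infinite length and the path may be degenerate. We remove the degeneracy by pinning finitely many observables of the path, in the spirit of \cite{Bol}. What remains is a finite-dimensional Laplace integral. Its phase is \emph{analytic}, although $F$ is only smooth, because the Hamiltonian of a pair interaction is a polynomial in the measure and its momentum. Resolution of singularities then gives the asymptotics.

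We prove two theorems. Theorem~\ref{th1}, in Section~\ref{sec2}, gives the sharp escape rate, the exponential law and the probabilities of the possible destinations. It applies in particular to every bistable equation, with no further hypothesis. Theorem~\ref{th2}, in Section~\ref{sec3}, shows that the prefactor is a constant exactly when the optimal paths are non-degenerate, and computes this constant. Powers and logarithms are known to appear for reversible diffusions with degenerate critical points \cite{BG,WZ}. In our example with a power of $N$, all the equilibria are hyperbolic.

We do not treat $\R^d$, nor escape through periodic orbits or through the continua of saddles produced by convolution kernels. We also do not know an example with $\beta>0$.

\section{Escape from a stable invariant measure}\label{sec2}
\subsection{Main result}
Fix an integer $s>d/2+3$ and let $\|\cdot\|$ be the norm of the Sobolev space $H^{-s}(\T^d)$. It metrizes weak convergence on the compact set $\cP$ of probability measures. Closures, boundaries and the balls $B_r(\nu)$, $\bar B_r(\nu)$ are taken in $\cP$. We write $S_t$ for the semiflow of \eqref{MV} on $\cP$, and call its trajectories \emph{solutions}.

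The linearization at an invariant measure $\nu$ is
\[ A_\nu m=\Delta m-\dv\big(mF[\nu]+\nu F[m]\big),\qquad m\in E:=\{m\in H^{-s}:\ip m1=0\}. \]
It has compact resolvent and generates an analytic semigroup. We call $\nu$ \emph{stable} if $A_\nu$ has no eigenvalue in $\{\Re z\geq0\}$; this is the form taken here by the criterion of \cite{Cor}. We call $\nu$ a \emph{saddle} if it has exactly one such eigenvalue $\lambda$, counted with multiplicity, and $\lambda>0$. A saddle has two \emph{unstable orbits}, that is, non-constant solutions tending to $\nu$ as $t\to-\infty$, up to time shifts \cite[Th.~5.2.1]{Hen}.

Fix a stable $\nu_0$ and let $\cD:=\{\mu:S_t\mu\to\nu_0\}$. By \cite[Th.~5.1.1]{Hen}, $\cD$ is open and its compact subsets are attracted uniformly. The sets $\cD$, $\bar\cD$, $\partial\cD$ and $\cP\setminus\cD$ are forward invariant. An \emph{exit saddle} is a saddle with one unstable orbit contained in $\cD$ (the inner orbit) and the other not contained in $\bar\cD$ (the outer orbit).

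The Dawson--G\"artner action of a continuous path $\gamma$ in $\cP$ is
\begin{equation}\label{action}
I(\gamma):=\inf\Big\{\int\ip{\gamma_t}{|h_t|^2}\,\d t\ :\ \partial_t\gamma=\Delta\gamma-\dv\big(\gamma(F[\gamma]+2h)\big)\Big\}.
\end{equation}
For $\mu\in\bar\cD$, the quasipotential $V(\mu)$ is the infimum of $\liminf I(\gamma^n)$ over all sequences of paths $\gamma^n:[0,T_n]\to\cD$ with $\gamma^n_0\to\nu_0$ and $\gamma^n_{T_n}\to\mu$. It is lower semicontinuous. The barrier and the gate are
\[ V_*:=\min_{\partial\cD}V,\qquad \cG:=\{\mu\in\partial\cD:V(\mu)=V_*\}. \]

\begin{assumption}\label{ass}
We have $\cD\neq\cP$, and every solution starting in $\cG$ converges to an exit saddle.
\end{assumption}

\begin{theorem}\label{th1}
Under Assumption~\ref{ass}, $0<V_*<\infty$ and $\cG$ is a finite set of exit saddles $\nu_1,\dots,\nu_J$. There exist constants $C_j>0$, rationals $\alpha_j\geq0$ and integers $\beta_j\geq0$ such that the rates
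\[ k^j_N:=C_jN^{\alpha_j}(\log N)^{\beta_j}e^{-NV_*},\qquad k_N:=\sum_{j=1}^Jk^j_N \]
have the following properties. Let $\cT\subset\cP\setminus\bar\cD$ be a closed set whose interior meets the outer orbit of each $\nu_j$, and let $\tau_N:=\inf\{t:\mu^N_t\in\cT\}$. As $N\to\infty$, uniformly over initial configurations with $\mu^N_0$ in a compact subset of $\cD$:
\begin{enumerate}
\item $\P(k_N\tau_N>t)\to e^{-t}$ for all $t\geq0$.
\item If $\cT$ is the disjoint union of two closed sets $\cT',\cT''$ and none of these outer orbits meets both, then
\[ \P\big(k_N\tau_N>t,\ \mu^N_{\tau_N}\in\cT'\big)=e^{-t}\,{\sum_j}'\,k^j_N/k_N+o(1), \]
where the sum is over the saddles whose outer orbit meets $\cT'$.
\item Suppose that, for some $V'<V_*$, every $\mu\in\cP$ is joined to $\cD\cup\operatorname{int}\cT$ by a path of action at most $V'$. Then $k_N\,\E\tau_N\to1$.
\end{enumerate}
\end{theorem}

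\subsection{Remarks and examples}
\subsubsection*{On the assumptions}
Assumption~\ref{ass} holds as soon as every solution on $\partial\cD$ converges to an exit saddle, a property of \eqref{MV} alone. In general the dynamics away from $\cG$ is arbitrary. The condition in (c) excludes deeper traps, which could dominate the mean even if rarely visited. By Lemma~\ref{control}(a) below, it always holds for $\cT=\{\dist(\cdot,\cD)\geq\eta\}$ with $\eta$ small.

\subsubsection*{Bistable equations}
Call \eqref{MV} \emph{bistable} if it has two stable invariant measures $\nu_0,\nu_0'$ and a saddle whose unstable orbits converge to $\nu_0$ and $\nu_0'$, and if every solution converges to one of these three measures. Then the saddle attracts $\partial\cD$. The condition in (c) holds with $V'$ arbitrarily small, again by Lemma~\ref{control}(a).

\begin{corollary}\label{cor}
Let \eqref{MV} be bistable and let $\tau_N$ be the hitting time of a small closed ball around $\nu_0'$. There are $C>0$, a rational $\alpha\geq0$ and an integer $\beta\geq0$ such that, whenever the deterministic initial data $\mu^N_0$ converge to a point of $\cD$,
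\[ \E\tau_N\sim C^{-1}N^{-\alpha}(\log N)^{-\beta}e^{NV_*}, \]
and $\tau_N/\E\tau_N$ converges in law to a standard exponential variable.
\end{corollary}

\subsubsection*{Explicit examples}
\begin{proposition}\label{ex}
\begin{enumerate}
\item The bistable kernels form an open subset of $C^\infty$. For $d=1$ it contains $F(x,y)=-3\sin x\cos y$, and so all its small perturbations, gradient or not.
\item For $d=2$, the kernel
\[ F(x,y)=\big(-3\sin x_1\cos y_1+b\cos(x_2-y_2),\ 0\big) \]
is bistable for every $b\in\R$. For $b$ large, the exponent in Corollary~\ref{cor} satisfies $\alpha\geq1/4$.
\end{enumerate}
\end{proposition}
The proof is in the Appendix. By (b), the classical form $\E\tau_N\sim C^{-1}e^{NV_*}$ is false in general.

\subsection{Notations}
We abbreviate $B_\rho:=B_\rho(\nu_0)$. Constants $C$ may change from line to line.

\emph{Large deviations.} We use the theorem of \cite{DG87}, see also \cite{BDF}; it passes to the torus by projection from $\R^d$. The action has compact sublevel sets in $C([0,L];\cP)$. If the deterministic initial data $\mu^N_0$ converge to $\mu$, then $\mu^N$ satisfies the large deviation principle with speed $N$ and rate $I$ restricted to $\{\gamma_0=\mu\}$. Since $\cP$ is compact, for $Z\subset\cP$ closed and $\Psi:C([0,L];\cP)\to[-\infty,0]$ upper semicontinuous,
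\begin{equation}\label{LD}
\limsup_{N\to\infty}\frac1N\log\sup_{\mu^N_0\in Z}\E\,e^{N\Psi(\mu^N)}\leq-\inf\{I(\gamma)-\Psi(\gamma):\gamma_0\in Z\}.
\end{equation}
Moreover, $I(\gamma)$ is the minimum of $\E\int|h_t|^2\d t$ over the processes with marginals $\gamma_t$ such that $\d X_t=(F[\gamma_t](X_t)+2h_t)\d t+\sqrt2\,\d B_t$ with $h$ adapted. This follows from the superposition principle \cite{Tre} and Jensen's inequality.

\emph{The generator.} Let $g$ be smooth on an open subset of the affine space $\nu_0+E$. Its derivative $Dg(\mu)$ belongs to $H^s$ modulo constants, and $\nabla Dg(\mu)$ is its Lions derivative. For a bilinear form $M$ on $E$, put $\Tr_\mu M:=\sum_{i=1}^d\int M[\partial_i\delta_x,\partial_i\delta_x]\,\mu(\d x)$. For $\mu\in\cP$, set
\[ \cL g:=\ip\mu{\Delta Dg+F[\mu]\cdot\nabla Dg},\quad \Gamma(g,g'):=\ip\mu{\nabla Dg\cdot\nabla Dg'},\quad \Tr D^2g:=\Tr_\mu D^2g(\mu), \]
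and $\Gamma(g):=\Gamma(g,g)$. By the chain rule, the generator of $\mu^N$ satisfies, for $G\in C^2(\R)$,
\begin{equation}\label{gen}
\cL_Ng=\cL g+\tfrac1N\Tr D^2g,\qquad \cL_NG(g)=G'(g)\cL_Ng+\tfrac1NG''(g)\Gamma(g).
\end{equation}

\emph{The Hamiltonian system.} For a vector-valued distribution $\jmath$, let $F^*[\jmath](y):=\ip\jmath{F(\cdot,y)}$. The extremals of $I$ will be seen to solve
\begin{equation}\label{HS}
\partial_t\gamma=\Delta\gamma-\dv\big(\gamma(F[\gamma]+2\nabla p)\big),\qquad
-\partial_tp=\Delta p+F[\gamma]\cdot\nabla p+|\nabla p|^2+F^*[\gamma\nabla p].
\end{equation}
We use mild solutions in $(\nu_0+E)\times H^{s+1}$, with $p$ always taken modulo constants. Since $H^s$ is an algebra, the nonlinear terms are continuous quadratic maps into $H^{-s-1}\times H^s$. A bounded real solution has $\gamma_t\in\cP$ if it starts in $\cP$, and also if it is defined on $(-\infty,0]$. Both facts follow by duality with the linear backward Kolmogorov equation of drift $F[\gamma]+2\nabla p$, whose solutions converge to constants in $H^s$.

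The linearization of \eqref{HS} is
\begin{equation}\label{LS}
\partial_tm=A_tm-2\dv(\gamma\nabla q),\qquad -\partial_tq=A_t^*q+R_tm,
\end{equation}
where
\[ A_tm:=\Delta m-\dv\big(m(F[\gamma_t]+2\nabla p_t)+\gamma_tF[m]\big),\qquad R_tm:=F[m]\cdot\nabla p_t+F^*[m\nabla p_t]. \]
A direct computation gives
\begin{equation}\label{env}
\frac{\d}{\d t}\ip{m_t}{p_t}=\ip{m_t}{|\nabla p_t|^2}+2\ip{\gamma_t}{\nabla p_t\cdot\nabla q_t}.
\end{equation}
The right-hand side is the first variation of the running cost $\ip\gamma{|\nabla p|^2}$.

\subsection{The neighborhood of a saddle}
\begin{proposition}\label{saddle}
Let $\nu$ be an exit saddle with unstable eigenvalue $\lambda$. There are analytic functions $u,v$ near $\nu$ in $\nu_0+E$, with $Du$ analytic into $H^{2s}$, $u(\nu)=0$ and $\Gamma(u)(\nu)=\lambda$, such that the following holds on $\bar B_r(\nu)$ for every small $r>0$.
\begin{enumerate}
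\item $\Gamma(u)\geq\lambda/2$, $\ \cL u=u\,\Gamma(u)$, and $\ \cL v-2u\,\Gamma(u,v)-v\,\Gamma(u)+\Tr D^2u=0$.
\item Let $U:=u^2/2$. From each $\mu$ there is a path on $[0,\infty)$ converging to $\nu$, of action at most $U(\mu)$. A path in $\bar B_r(\nu)$ from $\mu$ to $\mu'$ has action at least $U(\mu)-U(\mu')$.
\item If $u(\mu)<0$ then $\mu\in\cD$, and if $u(\mu)>0$ then $\mu\notin\bar\cD$. On $\{u=0\}$, $S_t\mu\to\nu$ uniformly. A solution that lies in $\bar B_r(\nu)$ for all $t\leq0$ is $\nu$ or an unstable orbit.
\end{enumerate}
\end{proposition}
\begin{proof}
\step1 Let $A_\nu^*\phi=\lambda\phi$. The function $\phi$ is smooth and $\nu$ has a smooth positive density, so we can impose $\ip\nu{|\nabla\phi|^2}=\lambda$. Let $\kappa\geq0$ be smaller than the distance from the spectrum of $A_\nu$ to the imaginary axis. Consider on $[0,\infty)$
\[ \partial_tm=A_\nu m-2\dv(\nu\nabla q)+f,\qquad-\partial_tq=A_\nu^*q+g,\qquad m_0\text{ given}, \]
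with $e^{\kappa t}(f,g)$ bounded in $H^{-s-1}\times H^s$. There is a unique solution with $e^{\kappa t}(m,q)$ bounded in $H^{-s}\times H^{s+1}$. Indeed, the second equation determines $q$ up to a term $ce^{-\lambda t}\phi$. The first one then has a solution in this class if and only if
\[ \ip{m_0}\phi+\int_0^\infty e^{-\lambda t}\big(2\ip\nu{\nabla q_t\cdot\nabla\phi}+\ip{f_t}\phi\big)\d t=0, \]
and $c$ appears here with coefficient one.

Take $\kappa>0$. By the analytic implicit function theorem, for $\mu$ in a complex neighborhood of $\nu$, \eqref{HS} has a unique solution $(\gamma^\mu,p^\mu)$ close to $(\nu,0)$ in this class with $\gamma^\mu_0=\mu$. It is analytic in $\mu$. Define
\[ U(\mu):=\int_0^\infty\ip{\gamma^\mu_t}{|\nabla p^\mu_t|^2}\,\d t, \]
where $|\xi|^2$ means $\xi\cdot\xi$ for complex $\xi$. Then $U(\nu+m)=\frac12\ip m\phi^2+O(\|m\|^3)$. By \eqref{env} and uniqueness, $p^\mu_t=-DU(\gamma^\mu_t)$.

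The local stable manifold of \eqref{MV} at $\nu$ is analytic, since the Lyapunov--Perron equation defining it is polynomial. It is thus the zero set of an analytic function $\xi$ with $D\xi(\nu)=\phi$. On it $p^\mu=0$ by uniqueness, so $U$ and $DU$ vanish. Hence $2U/\xi^2$ is analytic, and it equals $1$ at $\nu$. We set $u:=\xi\sqrt{2U/\xi^2}$.

This construction works in $H^{-a}\times H^{b+1}$ for all integers $b\geq a\geq s$, and the results agree near $\nu$ by uniqueness. So $u$ is analytic near $\nu$ for the $H^{-2s}$ norm. As $x\mapsto\partial_i\delta_x$ is $C^s$ into $H^{-2s}$, both $\Gamma(u)$ and $\Tr D^2u$ extend analytically to a neighborhood of $\nu$ in $\nu_0+E$. We can therefore define the analytic function
\[ v(\mu):=\int_0^\infty\exp\Big(-\int_0^t\Gamma(u)(\gamma^\mu_\theta)\,\d\theta\Big)\Tr D^2u(\gamma^\mu_t)\,\d t. \]

\step2 For $\mu\in\cP$, the path $\gamma^\mu$ lies in $\cP$, hence is $C^1$ in $H^{-s}$. Along it, the derivative of a function $g$ is $\cL g-2\Gamma(U,g)$. For $g=U$ this derivative is $-\Gamma(U)$, so $\cL U=\Gamma(U)$. This gives $\cL u=u\Gamma(u)$ where $u\neq0$. On the invariant manifold $\{u=0\}$ both sides vanish. For $g=v$ the derivative is $v\Gamma(u)-\Tr D^2u$. This proves (a). Along a path with control $h$,
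\begin{equation}\label{verif}
-\frac{\d}{\d t}U(\gamma_t)=\ip{\gamma_t}{|h_t|^2}-\ip{\gamma_t}{|h_t+\nabla DU(\gamma_t)|^2},
\end{equation}
and (b) follows.

\step3 The last two assertions of (c) are the stable and unstable manifold theorems. Fix a radius $r'$ for which they hold together with (a). Along a solution in $\bar B_{r'}(\nu)$, the sign of $u$ is constant and $|u|$ grows exponentially. The two unstable orbits leave $\nu$ in opposite directions, transversally to $\{u=0\}$. We choose the sign of $\phi$ so that $u<0$ on the inner one.

Let $\mu_n\to\nu$ with $u(\mu_n)>0$. The exit times $t_n$ of $S_t\mu_n$ from $B_{r'}(\nu)$ are finite and tend to infinity. Any limit of $S_{t_n+\cdot}\,\mu_n$ is an unstable orbit with $u\geq0$ for $t\leq0$, so it is the outer orbit. That orbit has a point outside $\bar\cD$, so $\mu_n\notin\bar\cD$ for large $n$. In the same way, $u(\mu_n)<0$ implies $\mu_n\in\cD$ for large $n$.
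\end{proof}

\subsection{Paths of almost minimal action}
\begin{lemma}\label{control}
\begin{enumerate}
\item For $\mu,\mu'\in\cP$, there is a path on $[0,1]$ from $\mu$ to $S_1\mu'$ of action at most $CW_2(\mu,\mu')^2$.
\item For $L>0$ there is $c_L>0$ with the following property. If $\gamma$ goes from $\mu$ to $\mu'$ in time at most $L$, then some path from $\mu$ to $S_1\mu'$ has action at most $(1-c_L)I(\gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $Y$ solve \eqref{MV} with initial law $\mu'$. Choose $Z\in\R^d$, with $(Y_0,Z)$ independent of the noise, such that $\Law(Y_0+Z)=\mu$ and $\E|Z|^2=W_2(\mu,\mu')^2$. The process $Y_t+(1-t)Z$ has a control bounded by $C(|Z|+\E|Z|)$.

(b) Represent $\gamma$ by a process with optimal control $h$. Solve the controlled McKean--Vlasov equation with the same noise and initial value, and with control $(1-\eps)h$. By Gr\"onwall's lemma, its final law is at $W_2$-distance at most $C_L\eps I(\gamma)^{1/2}$ from $\mu'$. Append the path of (a). The total action is at most $((1-\eps)^2+C_L'\eps^2)I(\gamma)$, and we take $\eps$ small.
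\end{proof}

By the definition of $V_*$ and compactness, for each $\eta>0$ there are $\rho>0$ and a compact set $K\subset\cD$ such that
\begin{equation}\label{barrier}
\text{every path starting in $\bar B_\rho$ with action at most $V_*-\eta$ stays in $\operatorname{int}K$.}
\end{equation}
Let $\cX:=C((-\infty,0];\cP)$ and $\cX_0:=\{\gamma\in\cX:\gamma_{-\infty}=\nu_0\}$, where $\gamma_{-\infty}$ is the limit at $-\infty$. A path on $[-T,0]$ is viewed as an element of $\cX$ which is constant before $-T$. Its action is still computed on $[-T,0]$.

\begin{lemma}\label{compact}
Let $K\subset\cD$ be compact and $L\geq0$. Let each $\gamma^n$ be in $\cX_0$ or be a path on some $[-T_n,0]$. Assume that $\gamma^n_{-\infty}\to\nu_0$, that $\gamma^n_t\in K$ for $t\leq-L$, and that $I(\gamma^n)\to\iota<\infty$. Then a subsequence converges locally uniformly to some $\gamma\in\cX_0$ with $I(\gamma)\leq\iota$. If $I(\gamma)=\iota$, this convergence is uniform.
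\end{lemma}
\begin{proof}
Compactness of the sublevel sets gives a limit $\gamma\in\cX$ with $I(\gamma)\leq\iota$. Since $K$ is uniformly attracted, the only solution on $(-\infty,0]$ with values in $K$ is $\nu_0$. Let $t_n\to-\infty$. Every limit of $\gamma_{t_n+\cdot}$ on $(-\infty,0]$ has zero action, so it is $\nu_0$. Thus $\gamma\in\cX_0$. If $I(\gamma)=\iota$, the action of $\gamma^n$ before $t_n$ tends to zero, and the same argument gives $\gamma^n_{t_n}\to\nu_0$. This implies uniform convergence.
\end{proof}
In particular, for each $\eps>0$ there are $\rho,c>0$ such that
\begin{equation}\label{small}
\text{every path starting in $\bar B_\rho$ and leaving $B_\eps$ has action at least $c$.}
\end{equation}
So $V_*>0$. Lemma~\ref{control}(a), with $\mu=\nu_0$ and $\mu'\notin\cD$, gives $V_*<\infty$.

\begin{lemma}\label{gate}
The gate is a finite set of exit saddles. Every $\gamma\in\cX_0$ with $I(\gamma)\leq V_*$ takes its values in $\cD\cap\{V\leq V_*\}$.
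\end{lemma}
\begin{proof}
Let $\mu\in\cG$. Take paths $\gamma^n$ realizing $V(\mu)$, shifted so that they end at time $0$. Their action on each $[-L,0]$ tends to zero. Otherwise Lemma~\ref{control}(b) would give paths of action at most $V_*-\eta$ whose endpoints tend to $S_1\mu\notin\cD$, contradicting \eqref{barrier}. Hence a limit of $\gamma^n$ is a solution on $(-\infty,0]$ ending at $\mu$. It lies in $\{V\leq V_*\}$ and cannot meet $\cD$, so it lies in $\cG$. Thus $\cG\subset S_t\cG$ for all $t$.

By Proposition~\ref{saddle}(c), an exit saddle uniformly attracts one of its neighborhoods in $\partial\cD$. By Assumption~\ref{ass} and compactness, a finite set of exit saddles uniformly attracts $\cG$. It therefore contains $\cG$.

Finally, let $\gamma\in\cX_0$ have $I(\gamma)\leq V_*$ and $\gamma_t\notin\cD$. Its action on some $[t-L,t]$ is positive, and Lemma~\ref{control}(b) again contradicts \eqref{barrier}.
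\end{proof}

Write $\cG=\{\nu_1,\dots,\nu_J\}$ and let $u_j,v_j$ be given by Proposition~\ref{saddle}. Fix $r$ so small that this proposition applies and that the balls $\bar B_r(\nu_j)$ are disjoint and do not contain $\nu_0$. Let $\cW$ be the union of $\{V\leq V_*\}$ and of the inner orbits of the $\nu_j$. This is a compact subset of $\bar\cD$, and $\cW\cap\partial\cD=\cG$. Let $\Sigma_j:=\bar B_r(\nu_j)\setminus B_{r/2}(\nu_j)$. As $\cW\cap\Sigma_j$ is a compact subset of $\cD$, every small $\delta>0$ satisfies
\begin{equation}\label{delta}
u_j\leq-3\delta\quad\text{on }\cW\cap\Sigma_j,\qquad 1\leq j\leq J.
\end{equation}
Fix such a $\delta$ and define
\[ \Phi_j:=-\tfrac12u_j^2-\tfrac12(u_j+\delta)^2\ \text{ on }\bar B_r(\nu_j),\qquad\Phi_j:=-\infty\ \text{ on the rest of }\cP. \]
This function is upper semicontinuous and $\Phi_j\leq-\delta^2/4$.

\begin{lemma}\label{minim}
We have $I(\gamma)-\Phi_j(\gamma_0)\geq V_*$ on $\cX_0$. The set $\cM_j$ where equality holds is not empty. Its elements take their values in $\cW\cap\cD$ and satisfy $\gamma_0\in B_{r/2}(\nu_j)$ and $u_j(\gamma_0)=-\delta$.
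\end{lemma}
\begin{proof}
If $\gamma_0\in\bar B_r(\nu_j)$, prolong $\gamma$ towards $\nu_j$ by Proposition~\ref{saddle}(b). Then \eqref{barrier} gives
\begin{equation}\label{IU}
I(\gamma)+\tfrac12u_j(\gamma_0)^2\geq V_*.
\end{equation}
With Lemma~\ref{gate} and \eqref{delta}, this proves everything except $\cM_j\neq\emptyset$.

Take paths realizing $V(\nu_j)$. Their positions at the last visit to $\Sigma_j$ accumulate in $\cW$, so $u_j\leq-2\delta$ there for large $n$. They later cross $\{u_j=-\delta\}$, and we stop them at such a crossing. By Proposition~\ref{saddle}(b), the stopped paths have action at most $V_*-\delta^2/2+o(1)$. By \eqref{barrier} and Lemma~\ref{compact}, they have a limit in $\cM_j$.
\end{proof}

\subsection{Localization over long times}
The estimates of this subsection follow the method of Freidlin and Wentzell \cite{FW}. Let $K\subset\cD$ be compact and $\rho>0$. For some integer $L_0$ we have $S_{L_0}K\subset B_\rho$, so going from $K$ to $\cP\setminus B_\rho$ in time $L_0$ has a positive minimal cost. Hence there is an integer $L_1$ such that
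\begin{equation}\label{long}
\gamma_0,\gamma_1,\dots,\gamma_{L_1}\in K\setminus B_\rho\quad\Longrightarrow\quad I(\gamma)\geq V_*+1.
\end{equation}
Let $Z\supset\cP\setminus\operatorname{int}K$ be closed. If all paths from $\bar B_\rho$ to $Z$ have action at least $\iota\leq V_*$, then, uniformly in $\mu^N_0\in\bar B_\rho$ and $T\geq0$,
\begin{equation}\label{hit}
\P(\mu^N\text{ hits $Z$ by time }T)\leq(T+1)\,e^{-N(\iota-o(1))}.
\end{equation}
Indeed, suppose the first hit occurs in $[n,n+1]$. Either $\mu^N$ is in $\bar B_\rho$ at an integer time of $[n-L_1,n]$, or it is in $K\setminus B_\rho$ at all these times. In both cases we apply the Markov property and \eqref{LD}.

By \eqref{small} and \eqref{hit}, for each small $\eps_1>0$ there are $\rho,c>0$ such that, for $\mu^N_0\in\bar B_\rho$ and $N$ large,
\begin{equation}\label{conf}
\P(\mu^N\text{ leaves $B_{\eps_1}$ by time }e^{cN})\leq e^{-cN},\qquad
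\sup_{N/2\leq t\leq e^{cN}}\P(\mu^N_t\notin B_\eps)\leq e^{-c_\eps N}.
\end{equation}
The first bound is the analogue on the torus of the result of \cite{CC}. The second holds for every $\eps>0$ with some $c_\eps>0$. It follows from the first and from \eqref{LD} on a bounded interval ending at $t$.

Define $\omega^T\in\cX$ by $\omega^T_t:=\mu^N_{\max(T+t,0)}$. Let $\dist_\infty$ be the uniform distance on $\cX$; the distance to the empty set is $+\infty$.

\begin{lemma}\label{local}
Let $L\geq0$ and let $\Psi:C([-L,0];\cP)\to[-\infty,0]$ be upper semicontinuous. Assume that $I-\Psi\geq c_0>0$ on $C([-L,0];\cP)$, and that $\cJ(\gamma):=I(\gamma)-\Psi(\gamma|_{[-L,0]})\geq V_*$ on $\cX_0$. Then $\cM:=\{\gamma\in\cX_0:\cJ(\gamma)=V_*\}$ is compact for $\dist_\infty$. For each $\eps>0$ there are $\rho,c>0$ such that, for $N$ large, $\mu^N_0\in\bar B_\rho$ and $N\leq T\leq e^{cN}$,
\[ \E\big[e^{N\Psi(\omega^T)};\ \dist_\infty(\omega^T,\cM)\geq\eps\big]\leq e^{-N(V_*+c)}. \]
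\end{lemma}
\begin{proof}
We may assume $c_0<V_*$. Take $K$ from \eqref{barrier} with $\eta=c_0/2$; we may also assume $B_\eps\subset K$. Consider paths, in $\cX_0$ or of finite length at least $L$, whose initial points tend to $\nu_0$ and with $\limsup\cJ\leq V_*$. Their action before $-L$ is at most $V_*-c_0+o(1)$, so they stay in $K$ until then. Lemma~\ref{compact} gives a limit $\gamma\in\cX_0$. Since $\cJ(\gamma)\geq V_*$, neither $I$ nor $-\Psi$ can drop in the limit. So $\gamma\in\cM$ and the convergence is uniform.

This proves that $\cM$ is compact. With \eqref{small}, it also allows us to choose $c_1\in(0,V_*)$, and then $\rho$, such that paths starting in $\bar B_\rho$ satisfy:
\begin{itemize}
\item[(i)] $\cJ\geq V_*+c_1$ if $\dist_\infty(\cdot,\cM)\geq\eps/2$;
\item[(ii)] $\cJ\geq V_*-c_1/2$ in all cases;
\item[(iii)] $I\geq c_1$ if the path leaves $B_{\eps/4}$.
\end{itemize}
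Take $L_1$ from \eqref{long}. We split the expectation into four parts, and use \eqref{LD}, \eqref{hit} and the Markov property in each.

First, $\omega^T$ may leave $\operatorname{int}K$ before $-L$. This contributes at most $(T+1)e^{-N(V_*-c_0/2+c_0-o(1))}$. Second, it may lie in $K\setminus B_\rho$ at all the times $-L-k$, $0\leq k\leq L_1$. This contributes at most $e^{-N(V_*+1-o(1))}$. Otherwise $\omega^T_{-L-k}\in B_\rho$ for some $k\leq L_1$. Third, its restriction to $[-L-k,0]$ may be at distance at least $\eps/2$ from $\cM$. By (i), this contributes at most $e^{-N(V_*+c_1-o(1))}$. In the remaining case, $\omega^T$ must have left $B_{\eps/4}$ before $-L-k$. By (ii) and (iii), this contributes at most $(T+1)e^{-N(V_*+c_1/2-o(1))}$. We conclude by taking $c$ small.
\end{proof}
The lemma applies to $\Psi=\Phi_j$, with $L=0$ and $\cM=\cM_j$.

\subsection{A Laplace method on an infinite time interval}\label{seclap}
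In this subsection we fix $j$ and drop it from the notation.

\begin{proposition}\label{laplace}
Let $a>0$ be continuous on $\bar B_r(\nu_j)$. There are $C_j,\rho,c>0$, a rational $\alpha_j\geq0$ and an integer $\beta_j\geq0$ such that, uniformly in $\mu^N_0\in\bar B_\rho$ and $N\leq T\leq e^{cN}$,
\[ \E\big[a(\mu^N_T)e^{N\Phi(\mu^N_T)}\big]=(1+o(1))\,C_jN^{\alpha_j}(\log N)^{\beta_j}e^{-NV_*}. \]
\end{proposition}
We use the following consequence of Hironaka's resolution of singularities; see \cite[Ch.~7]{AGV} and \cite{Lin}. It is stated there for smooth amplitudes, and extends to continuous ones by uniform approximation. The case of a constant phase is trivial.

\begin{lemma}\label{hiro}
Let $S$ be real analytic near $0\in\R^n$, with $S\geq S(0)$. There are a rational $\varrho\geq0$, an integer $\beta\geq0$ and a neighborhood of $0$ such that, for every continuous $\psi\geq0$ supported in it,
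$N^\varrho(\log N)^{-\beta}\int\psi\,e^{-N(S-S(0))}\d z$ has a finite limit. This limit is positive if $\psi(0)>0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{laplace}]
In Steps 1 to 5 we fix $\gamma\in\cM$.

\step1 \emph{The momentum.} Let $h$ be the optimal control of $\gamma$ and let $f_t:=F^*[\gamma_th_t]$. For each $k$, the function $t\mapsto\|f_t\|_{C^k}$ is square integrable on $(-\infty,0]$. Let $p$ solve
\[ -\partial_tp=\Delta p+F[\gamma]\cdot\nabla p+|\nabla p|^2+f,\qquad p_0=D\Phi(\gamma_0)\in H^{2s}. \]
This is a linear equation for $e^p$, so $p$ exists for all $t\leq0$. We claim that $h=\nabla p$.

In terms of the flux $\jmath=\gamma(F[\gamma]+2h)$, the action is $\frac14\iint|\jmath-\gamma F[\gamma]|^2/\gamma$. It is convex in $(\gamma,\jmath)$ when the argument of $F[\cdot]$ is frozen, and the constraint $\partial_t\gamma=\Delta\gamma-\dv\jmath$ is linear. Let $(\gamma',\jmath')$ be a competitor of finite action on $[-L,0]$ with $\gamma'_{-L}=\gamma_{-L}$, and write $\jmath'=\gamma'(F[\gamma]+2h')$. Compare $(\gamma,\jmath)$ with $(1-\eps)(\gamma,\jmath)+\eps(\gamma',\jmath')$ and let $\eps\downarrow0$. We find that $(\gamma,h)$ minimizes
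\[ \int_{-L}^0\ip{\gamma'_t}{|h'_t|^2-f_t}\,\d t-\ip{\gamma'_0}{p_0}=\int_{-L}^0\ip{\gamma'_t}{|h'_t-\nabla p_t|^2}\,\d t-\ip{\gamma_{-L}}{p_{-L}}. \]
The choice $h'=\nabla p$ proves the claim. So $(\gamma,p)$ solves \eqref{HS}.

The unit-time transition densities of the diffusion with drift $F[\gamma_t]$ are uniformly bounded above and below. The Feynman--Kac formula and Birkhoff's contraction theorem give $\vartheta<1$ such that
\[ \osc p_{t-1}\leq\vartheta\osc p_t+2\int_{t-1}^t\|f_\theta\|_\infty\,\d\theta. \]
Hence $\osc p_t\to0$ as $t\to-\infty$, and $p_t\to0$ in $H^{2s}$ by parabolic regularity.

It follows that $A_t-A_{\nu_0}$ is an operator of order one whose norm tends to zero as $t\to-\infty$. The equation for $p$ is a perturbation of $-\partial_tp=A^*_{\nu_0}p$ of the same kind. Let $\Pi(t,\theta)$ be the evolution operator of $A_t$ on distributions of zero mass. The stability of $\nu_0$ and the singular Gr\"onwall lemma \cite[Ch.~7]{Hen} give $\kappa>0$ such that, for $\theta<t\leq0$ and $i\in\{0,1\}$,
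\begin{equation}\label{decay}
\begin{gathered}
\|p_t\|_{H^{2s}}+\|R_t\|_{H^{-s}\to H^s}\leq Ce^{2\kappa t},\\
\|\Pi(t,\theta)\|_{H^{-s-i}\to H^{-s}}+\|\Pi(t,\theta)^*\|_{H^{s+1-i}\to H^{s+1}}\leq C(t-\theta)^{-i/2}e^{-2\kappa(t-\theta)}.
\end{gathered}
\end{equation}

\step2 \emph{Pinning.} Consider the Hilbert space of vector fields $k$ with $|k|_\gamma^2:=\int_{-\infty}^0\ip{\gamma_t}{|k_t|^2}\d t<\infty$. Set $m^k_t:=-2\int_{-\infty}^t\Pi(t,\theta)\dv(\gamma_\theta k_\theta)\,\d\theta$, so that $\sup_t\|m^k_t\|\leq C|k|_\gamma$. The second variation is
\[ Q(k):=|k|_\gamma^2-\frac12\int_{-\infty}^0\ip{m^k_t}{R_tm^k_t}\,\d t-\frac12D^2\Phi(\gamma_0)[m^k_0,m^k_0]. \]
Each map $k\mapsto m^k_t$ is compact, because $\Pi(t,t-\eps)$ is compact and $m^k_t=\Pi(t,t-\eps)m^k_{t-\eps}+O(\sqrt\eps\,|k|_\gamma)$. By \eqref{decay} and dominated convergence, $Q(k)-|k|^2_\gamma$ is sequentially weakly continuous.

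We claim that there are $n\geq0$, times $t_1,\dots,t_n<0$, smooth functions $\zeta_1,\dots,\zeta_n$ and $c_2>0$ such that
\begin{equation}\label{coer}
Q(k)+\frac12\sum_{i=1}^n\ip{m^k_{t_i}}{\zeta_i}^2\geq c_2|k|_\gamma^2.
\end{equation}
Enumerate the pairs $(t_i,\zeta'_i)$ made of a negative rational and a real Fourier mode, and try $\zeta_i=n\zeta'_i$, $c_2=1/2$. If this failed for every $n$ at a unit vector $k_n$, any weak limit $k$ would have $m^k=0$. Then $Q(k_n)\to1$, a contradiction. If $Q$ is itself coercive, we take $n=0$. Define $\ell:\cX\to\R^n$ by $\ell_i(\omega):=\ip{\omega_{t_i}-\gamma_{t_i}}{\zeta_i}$.

\step3 \emph{A boundary value problem, solved uniformly in its length.} For $t\in[-\infty,0]$, we look for $(\tilde\gamma,\tilde p)$ solving \eqref{HS} on $[t,0]$ away from the $t_i$, with $\tilde\gamma$ continuous and
\begin{equation}\label{BVP}
\tilde\gamma_t=\mu,\qquad\tilde p_0=D\Phi(\tilde\gamma_0),\qquad\tilde p_{t_i}-\tilde p_{t_i+}=-(\ell_i(\tilde\gamma)-z_i)\zeta_i\quad\text{for }t_i\geq t.
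\end{equation}
Here $\Phi$ denotes its analytic expression near $\gamma_0$, and jumps at equal times are added. For $t=-\infty$ the first condition is dropped. We measure $(m,q)=(\tilde\gamma-\gamma,\tilde p-p)$ in the norm
\[ \sup_{t\leq\theta\leq0}\big(\|m_\theta\|+e^{-\kappa\theta}\|q_\theta\|_{H^{s+1}}\big). \]
The linearized problem is \eqref{LS} with source terms and with inhomogeneous initial, terminal and jump conditions. We measure the sources in the same weighted norm with one derivative less, and let $\mathsf d$ be the total size of the data.

Given $k$ supported in $[t,0]$, solve the first equation with $k$ in place of $\nabla q$, and then solve the second equation backward. By \eqref{decay}, the resulting pair has norm at most $C(|k|_\gamma+\mathsf d)$. Also $\nabla q=\mathsf Kk+k^\flat$, where $\mathsf K$ is linear and $|k^\flat|_\gamma\leq C\mathsf d$. For zero data and $k'$ supported in $[t,0]$, integrating the derivative of $\ip{m^{k'}}q$ gives
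\[ 2(\mathsf Kk,k')_\gamma=\int_t^0\ip{m^{k'}_\theta}{R_\theta m^k_\theta}\,\d\theta+D^2\Phi(\gamma_0)[m^k_0,m^{k'}_0]-\sum_i\ip{m^k_{t_i}}{\zeta_i}\ip{m^{k'}_{t_i}}{\zeta_i}. \]
So $1-\mathsf K\geq c_2$ by \eqref{coer}, and the equation $k=\nabla q$ has a unique solution. The linearized problem thus has an inverse bounded \emph{independently of $t$}.

The remaining terms are $-\dv(m(F[m]+2\nabla q))$ in the first equation, $F[m]\cdot\nabla q+|\nabla q|^2+F^*[m\nabla q]$ in the second, and the Taylor remainder of $D\Phi$. They are analytic and of second order in our norms, uniformly in $t$. For the second equation this uses that each term contains $q$.

The contraction principle now gives $r_1>0$ and $C$, independent of $t$, with the following property. For complex $(\mu,z)$ with $\|\mu-\gamma_t\|<r_1$ and $|z|<r_1$, problem \eqref{BVP} has a solution, unique in a ball of fixed radius, which is analytic and $C$-Lipschitz in $(\mu,z)$. By uniqueness, its restriction to $[\theta,0]$ is the solution issued from $\tilde\gamma_\theta$, provided $\|\tilde\gamma_\theta-\gamma_\theta\|<r_1$.

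\step4 \emph{The value function.} Using this solution, define
\[ \Phi^z_t(\mu):=\Phi(\tilde\gamma_0)-\frac12\sum_{t_i\geq t}(\ell_i(\tilde\gamma)-z_i)^2-\int_t^0\ip{\tilde\gamma_\theta}{|\nabla\tilde p_\theta|^2}\,\d\theta. \]
By \eqref{env} and \eqref{BVP}, $D\Phi^z_t(\mu)=\tilde p_t$. Cauchy's estimates give, for $\|\mu-\gamma_t\|\leq r_1/2$,
\begin{equation}\label{cauchy}
\|D\Phi^z_t(\mu)\|_{H^{s+1}}+\|D^2\Phi^z_t(\mu)\|_{H^{-s}\to H^{s+1}}\leq Ce^{\kappa t}.
\end{equation}
Between the $t_i$, and for $t'>t$ close to $t$, we have $\Phi^z_{t'}(\tilde\gamma_{t'})=\Phi^z_t(\mu)+\int_t^{t'}\ip{\tilde\gamma_\theta}{|\nabla\tilde p_\theta|^2}\d\theta$. So $\Phi^z_t(\mu)$ is jointly continuous there, and so are its directional derivatives in $\mu$, by Cauchy's formula. For $\mu\in\cP$ and $z$ real, $\tilde\gamma$ is piecewise $C^1$ in $H^{-s}$. Letting $t'\downarrow t$ gives a continuous right derivative in $t$, hence
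\begin{equation}\label{HJ}
\partial_t\Phi^z_t+\cL\Phi^z_t+\Gamma(\Phi^z_t)=0,\qquad\Phi^z_{t_i}(\mu)=\Phi^z_{t_i+}(\mu)-\tfrac12\big(\ip{\mu-\gamma_{t_i}}{\zeta_i}-z_i\big)^2.
\end{equation}

For $t=-\infty$, write $\gamma^z$ for the path and $-S(z)$ for the value. The function $S$ is analytic, and \eqref{env} gives
\begin{equation}\label{gradS}
\nabla S(z)=z-\ell(\gamma^z).
\end{equation}
For small real $z$, the path $\gamma^z$ has finite action and stays in a compact subset of $\cD$. As in Lemma~\ref{compact}, it belongs to $\cX_0$. Lemma~\ref{minim} then gives $S(z)\geq V_*=S(0)$. Choose $r_2>0$ so small that this holds for $|z|\leq r_2$, that $\dist_\infty(\gamma^z,\gamma)\leq r_1/8$ there, and that Lemma~\ref{hiro} applies on this ball. Comparing $\mu$ with $\gamma^z_{-T}$ and using \eqref{cauchy}, we get
\begin{equation}\label{start}
\Phi^z_{-T}(\mu)=-S(z)+O(e^{-\kappa T})\qquad\text{for }\|\mu-\gamma_{-T}\|\leq r_1/2.
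\end{equation}

\step5 \emph{Change of measure.} Write $\omega=\omega^T$ and let $\cE$ be the event $\{\sup_{-T\leq t\leq0}\|\omega_t-\gamma_t\|<r_1/2\}$. Let $\chi:\cX\to[0,1]$ be continuous for local uniform convergence. Take $\rho\leq\eps_1$ and $c$ from \eqref{conf}, with $\eps_1\leq r_1/8$. We claim that, uniformly in $|z|\leq r_2$, $\mu^N_0\in\bar B_\rho$ and $N\leq T\leq e^{cN}$,
\begin{equation}\label{pinned}
\E\big[\chi(\omega)a(\omega_0)e^{N\Phi(\omega_0)-\frac N2|\ell(\omega)-z|^2};\cE\big]=e^{-NS(z)}\big(\chi(\gamma^z)a(\gamma^z_0)e^{\Lambda(z)}+o(1)\big),
\end{equation}
where $\Lambda(z):=\int_{-\infty}^0\Tr D^2\Phi^z_t(\gamma^z_t)\,\d t$ is continuous in $z$.

Let $\Q$ be the law under which the particles receive the additional drift $2\nabla D\Phi^z_t(\omega_t)$, until $\omega$ leaves the tube defining $\cE$. Apply It\^o's formula to $N\Phi^z_t(\omega_t)$. By \eqref{gen}, \eqref{HJ} and Girsanov's theorem, the left-hand side of \eqref{pinned} equals
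\[ e^{N\Phi^z_{-T}(\mu^N_0)}\,\E_\Q\Big[\chi(\omega)a(\omega_0)\exp\Big(\int_{-T}^0\Tr D^2\Phi^z_t(\omega_t)\,\d t\Big);\cE\Big]. \]
The first factor is $e^{-NS(z)}(1+o(1))$ by \eqref{start}. The integrand in the exponential is bounded by $Ce^{\kappa t}$. It is therefore enough to show that, along any sequence of parameters with $z_N\to z$, we have $\Q(\cE)\to1$ and $\omega\to\gamma^z$ locally uniformly in $\Q$-probability.

Fix a small $\eps>0$. Let $L$ be so large that all $t_i>-L$, that $\gamma_t\in B_{r_1/8}$ for $t\leq-L$, and that $\gamma^z_{-L}\in B_\eps$. Let $\mathcal A$ be the event that $\omega$ leaves $B_{r_1/8}$ by time $-L$ or that $\omega_{-L}\notin B_\eps$. By \eqref{conf}, $\P(\mathcal A)\leq e^{-c'N}$ for large $N$, with $c'>0$ independent of $L$. By \eqref{cauchy}, the relative entropy of $\Q$ with respect to $\P$ up to time $-L$ is at most $CNe^{-2\kappa L}$. The entropy inequality gives
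\[ \limsup_{N\to\infty}\Q(\mathcal A)\leq Ce^{-2\kappa L}/c'. \]
On $[-L,0]$, the drift under $\Q$ is Lipschitz in the position and in the measure, so the usual law of large numbers applies. Outside $\mathcal A$, the path $\omega$ is thus within $o(1)$, in probability, of the solution of \eqref{BVP} issued from $\omega_{-L}$. By Step~3, this solution is within $C\eps+o(1)$ of $\gamma^z$, with $C$ independent of $L$. In particular it stays strictly inside the tube. Letting $N\to\infty$, then $L\to\infty$, then $\eps\to0$ proves \eqref{pinned}.

\step6 \emph{Summation.} On the compact set $\cM$, uniform and local uniform convergence coincide. So each $\gamma\in\cM$ has a neighborhood $O_\gamma$, for local uniform convergence, with two properties: $|\ell|\leq r_2/2$ on $O_\gamma$, and every $\omega\in O_\gamma$ with $\dist_\infty(\omega,\cM)$ small enough lies in the tube of $\gamma$. Cover $\cM$ by finitely many of these sets. Take continuous functions $\chi_\gamma\geq0$, vanishing outside $O_\gamma$, with $\chi_\gamma(\gamma)>0$, whose sum is at most one and equals one near $\cM$. By Lemma~\ref{local}, after decreasing $\rho$ and $c$,
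\[ \E\big[a(\omega_0)e^{N\Phi(\omega_0)}\big]=\sum_\gamma\E\big[\chi_\gamma(\omega)a(\omega_0)e^{N\Phi(\omega_0)};\cE_\gamma\big]+O(e^{-N(V_*+c)}). \]
Consider one term. Let $\psi$ be a continuous cutoff, equal to one on $\{|z|\leq3r_2/4\}$ and supported in $\{|z|\leq r_2\}$. Uniformly on $O_\gamma$, we have $(N/2\pi)^{n/2}\int\psi(z)e^{-N|\ell(\omega)-z|^2/2}\d z\to1$. By Fubini's theorem and \eqref{pinned}, the term equals
\begin{equation}\label{term}
\Big(\frac N{2\pi}\Big)^{n/2}\int\psi(z)\big(\chi_\gamma(\gamma^z)a(\gamma^z_0)e^{\Lambda(z)}+o(1)\big)e^{-NS(z)}\,\d z.
\end{equation}
Apply Lemma~\ref{hiro} to the main amplitude, and to $\psi$ for the error. We find that \eqref{term} is equivalent to $C'N^{n/2-\varrho}(\log N)^\beta e^{-NV_*}$ with $C'>0$. Since $S(z)\leq V_*+C|z|^2$, we have $\varrho\leq n/2$. Keeping the dominant terms of the finite sum ends the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{th1}}
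We define $k^j_N$ by Proposition~\ref{laplace}, with the amplitude
\begin{equation}\label{amp}
a_j:=\frac1{2\pi}\,\Gamma(u_j)\,e^{-(2u_j+\delta)v_j}.
\end{equation}

\step1 \emph{A thin domain.} Let $\cO:=\{\dist(\cdot,\cW)<\eps_0\}$, with $\eps_0$ so small that
\[ \bar\cO\cap\cT=\emptyset,\qquad\bar\cO\setminus\cD\subset\bigcup_jB_{r/2}(\nu_j),\qquad u_j\leq-2\delta\ \text{ on }\bar\cO\cap\Sigma_j. \]
Let $\sigma$ be the exit time of $\mu^N$ from $\cO$.

Consider a solution on $(-\infty,0]$ with values in $\bar\cO$. If it has a limit point in $\cD$ as $t\to-\infty$, it is equal to $\nu_0$. Otherwise it stays in one ball $B_r(\nu_j)$ for $t$ near $-\infty$, so it is $\nu_j$ or an unstable orbit. If it ends on $\partial\cO$, it must therefore be an initial piece of an outer orbit. This piece lies in $B_{r/2}(\nu_j)\cap\{u_j>0\}$, and the orbit later enters $\operatorname{int}\cT$.

These endpoints form a compact set. We cover it by open sets $\cU_j$ with $\bar\cU_j\subset B_{r/2}(\nu_j)\cap\{u_j>0\}$. By the law of large numbers, we can take them so small that, from $\cU_j$, the system hits $\cT$ in bounded time with probability tending to one, uniformly. In the setting of (b), it does so in the part of $\cT$ met by the outer orbit of $\nu_j$.

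Let $Z:=\partial\cO\setminus\bigcup_j\cU_j$. Consider the closed set of paths on $[-L,0]$ which, for some $t\in[-1,0]$, stay in $\bar\cO$ on $[-L,t]$ and are in $Z$ at time $t$. Let $\Psi_Z$ be $0$ on this set and $-\infty$ elsewhere. By compactness, this set contains no solution if $L$ is large, so $\inf(I-\Psi_Z)>0$. By Lemma~\ref{gate}, $I-\Psi_Z>V_*$ on $\cX_0$. Hence Lemma~\ref{local} applies to $\Psi_Z$, with $\cM=\emptyset$.

Fix $\eps>0$ such that the paths within $\eps$ of $\cM_j$ stay in $\cO$ and end in $B_{r/2}(\nu_j)$. Fix $\eps_1$ such that $B_{\eps_1}\subset\cO\setminus\bigcup_j\bar B_r(\nu_j)$. Choose $\rho\leq\eps_1$ and $c<\min(\delta^2/4,V_*)$ for which \eqref{conf}, Proposition~\ref{laplace}, and Lemma~\ref{local} for $\Psi_Z$ and for each $\Phi_j$ all hold. Set $T_N:=e^{cN}$. From a compact subset of $\cD$, the system reaches $B_\rho$ in bounded time without leaving $\cD$, with probability tending to one. So we may assume that $\mu^N_0\in\bar B_\rho$.

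\step2 \emph{Returns to $B_\rho$.} From every $\mu\in\bar\cO$, there is a path of arbitrarily small action which enters $B_\rho$ or leaves $\bar\cO$. For $\mu\in\bar\cD$, use Lemma~\ref{control}(a) with $\mu'\in\cD$ close to $\mu$, and then follow the flow. Any other $\mu$ lies in some $B_{r/2}(\nu_j)$, with $u_j(\mu)\geq0$. If $u_j(\mu)=0$, follow the flow until it is close to $\nu_j\in\bar\cD$, and argue in the same way. If $u_j(\mu)>0$, the flow leaves $B_r(\nu_j)$ without entering $\cD$, so it leaves $\bar\cO$.

By the large deviation lower bound and compactness, there is $L_2$ such that, from any configuration, the system enters $B_\rho$ or leaves $\cO$ by time $L_2$ with probability at least $e^{-cN/4}$. By the Markov property, for $N$ large and any initial configuration,
\begin{equation}\label{return}
\P\big(\mu^N_t\in\cO\setminus B_\rho\text{ for all }t\leq T_N/2\big)\leq\exp(-e^{cN/2}).
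\end{equation}

\step3 \emph{Sub- and supersolutions.} Fix $j$ and write $u=u_j$, $v=v_j$. Let $\varphi_N(y):=\sqrt{N/2\pi}\,e^{-Ny^2/2}$ and
\[ G_N(y):=\int_{-\infty}^y\varphi_N(y')\int_{-\infty}^{y'+\delta}\varphi_N(y'')\,\d y''\,\d y',\qquad w^\pm:=u+\frac vN\pm\frac{c_3}{N^2}. \]
We have $0\leq G_N\leq1$, and $G_N\to1$ uniformly on $[y_0,\infty)$ for each $y_0>0$. For $y\leq-\delta$, both $G_N(y)$ and $G_N'(y)$ are at most $\sqrt N e^{-N(y^2+(y+\delta)^2)/2}$. By \eqref{gen}, for $w=w^\pm$,
\[ \cL_NG_N(w)=G_N'(w)\big[\cL_Nw-w\Gamma(w)\big]+\frac{\Gamma(w)}{2\pi}e^{-\frac N2(w^2+(w+\delta)^2)}. \]
By Proposition~\ref{saddle}(a), the terms of order $1$ and $1/N$ in the bracket vanish. The bracket is therefore $N^{-2}(\mp c_3\Gamma(w)+O(1))$, where $\Gamma(w)$ and the $O(1)$ do not depend on $c_3$. For $c_3$ large it has the sign $\mp$. The last term is $(a_j+o(1))e^{N\Phi_j}$.

Multiply $G_N(w^\pm)$ by a smooth cutoff function of $\|\mu-\nu_j\|^2$, equal to one on $B_{r/2}(\nu_j)$ and supported in $B_r(\nu_j)$. Call the result $g^\pm$. Since $u\leq-2\delta$ on $\bar\cO\cap\Sigma_j$, we obtain on $\bar\cO$
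\begin{equation}\label{subsuper}
\cL_Ng^+\leq f^+,\qquad\cL_Ng^-\geq f^-,\qquad f^\pm:=\big(a_j\pm\eta_N\pm C\sqrt N\,\mathbf 1_{\Sigma_j}\big)e^{N\Phi_j},
\end{equation}
for some sequence $\eta_N\to0$.

\step4 \emph{The exit law.} For $t\geq T_N$, let $\theta_t$ be the first time after $t-T_N$ at which $\mu^N\in\bar B_\rho$. Let $\mathcal F_t:=\{\theta_t\leq t-T_N/2,\ \theta_t<\sigma\}$. By \eqref{return}, the event $\{\sigma\geq t-1\}\setminus\mathcal F_t$ has probability at most $\exp(-e^{cN/2})$. On $\mathcal F_t$ we use the strong Markov property at $\theta_t$, with horizon $t-\theta_t\in[T_N/2,T_N]$. Uniformly in $t\geq T_N$, this gives
\begin{gather}
\P(\mathcal F_t)=\P(\sigma>t)+o(1),\qquad\P(\sigma>t,\ \mu^N_t\notin B_{\eps_1})=o(1),\label{e1}\\
\P\big(\sigma\in[t-1,t],\ \mu^N_\sigma\in Z\big)\leq2e^{-N(V_*+c)},\label{e2}\\
\E\big[f^\pm(\mu^N_t);\ \sigma>t\big]=k^j_N\big(\P(\sigma>t)+o(1)\big).\label{e3}
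\end{gather}
Here \eqref{e1} comes from \eqref{conf}, and \eqref{e2} from Lemma~\ref{local} for $\Psi_Z$. For \eqref{e3} we use Proposition~\ref{laplace} and \eqref{e1}. The paths that leave $\cO$ or end in $\Sigma_j$ are at distance at least $\eps$ from $\cM_j$, so by Lemma~\ref{local} they contribute $O(\sqrt Ne^{-N(V_*+c)})=o(k^j_N)$.

The times $t\leq T_N$ are negligible. Indeed, \eqref{conf} holds, $k_NT_N\to0$, and $T_N\sup|f^\pm|\leq CT_N\sqrt Ne^{-N\delta^2/4}\to0$.

Now let $t$ range over a bounded interval. Summing \eqref{e2} gives $\P(k_N\sigma\leq t,\ \mu^N_\sigma\in Z)\to0$. The functions $g^\pm$ tend to one on $\cU_j$, and vanish on $B_{\eps_1}$ and on $\cU_i$ for $i\neq j$. With \eqref{e1}, this yields
\[ \E\,g^\pm\big(\mu^N_{\sigma\wedge(t/k_N)}\big)=\P(k_N\sigma\leq t,\ \mu^N_\sigma\in\cU_j)+o(1). \]
Apply Dynkin's formula to $g^+$ and to $g^-$. By \eqref{subsuper} and \eqref{e3}, the two bounds match:
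\[ \P(k_N\sigma\leq t,\ \mu^N_\sigma\in\cU_j)=\frac{k^j_N}{k_N}\int_0^t\P(k_N\sigma>\theta)\,\d\theta+o(1). \]
Summing over $j$ and using Gr\"onwall's lemma, we get $\P(k_N\sigma>t)\to e^{-t}$. The left-hand side above is then $(1-e^{-t})k^j_N/k_N+o(1)$. By the choice of the $\cU_j$, this proves (a) and (b).

\step5 \emph{The mean.} Let $V'<V''<V_*$. Under the hypothesis of (c), the argument of Step~2 shows that the system reaches $B_\rho\cup\cT$ before time $e^{NV''}=o(1/k_N)$ with probability tending to one, uniformly over all configurations. With (a), this gives $\P(k_N\tau_N>2)\leq1/2$ from every configuration, for $N$ large. By the Markov property, $k_N\tau_N$ has uniformly exponential tails. So (c) follows from (a).\qed

\section{The Eyring--Kramers formula}\label{sec3}
\subsection{Main result}
We keep Assumption~\ref{ass} and fix $\nu_j\in\cG$, with unstable eigenvalue $\lambda$. An \emph{instanton} is a path $\gamma:\R\to\cP$ from $\nu_0$ to $\nu_j$ with $I(\gamma)=V_*$. We show below that instantons exist and solve \eqref{HS}, with a momentum $p$ bounded in $H^{2s}$. Thus $(\partial_t\gamma,\partial_tp)$ is a solution of \eqref{LS} on $\R$, bounded in $E\times H^{s+1}$. We call $\gamma$ \emph{non-degenerate} if its multiples are the only bounded solutions.

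Let $\dot I_t:=\ip{\gamma_t}{|\nabla p_t|^2}$. Given a small $\delta>0$, we fix the origin of time on each instanton by $\int_0^\infty\dot I_t\,\d t=\delta^2/2$. Let $\gamma$ be non-degenerate and $t\neq0$. For each initial value $m_t\in E$, the proof will show that \eqref{LS} has a unique bounded solution on $[t,\infty)$, where for $t<0$ we impose the jump
\[ q_{0-}=q_{0+}-\delta^{-2}\ip{m_0}{p_0}\,p_0. \]
This jump removes the mode due to time translations. Let $M_t$ be the linear map $m_t\mapsto q_t$, seen as a bilinear form on $E$. It plays the role of the solution of the backward Riccati equation in \cite{GSV}.

\begin{theorem}\label{th2}
\begin{enumerate}
\item If all instantons are non-degenerate, there are finitely many of them up to time shifts, and $\alpha_j=\beta_j=0$. For every small $\delta>0$,
\begin{equation}\label{EK}
C_j=\sum_\gamma\frac{\dot I_0}{2\pi\delta}\ \lim_{t\to+\infty}\sqrt{\frac\lambda{\dot I_t}}\,\exp\Big(\int_{-\infty}^t\Tr_{\gamma_\theta}M_\theta\,\d\theta\Big).
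\end{equation}
\item If some instanton is degenerate, then $\alpha_j\geq1/4$.
\end{enumerate}
\end{theorem}

\subsection{Proof}
We use the notation of Section~\ref{seclap}, with $u=u_j$, $v=v_j$ and $U=u^2/2$.

\step1 \emph{Instantons and $\cM_j$.} An instanton lies in $\cW$ by Lemma~\ref{gate}. After its last visit to $\Sigma_j$ it crosses $\{u=-\delta\}$, and we put the origin of time there. Its action is at least $\delta^2/2$ after time $0$, by Proposition~\ref{saddle}(b), and at least $V_*-\delta^2/2$ before, by \eqref{IU}. Both bounds are therefore equalities. So its restriction to $(-\infty,0]$ is in $\cM_j$, and by \eqref{verif} its control is $-\nabla DU(\gamma_t)$ for $t>0$. Conversely, each element of $\cM_j$ extends in this way to an instanton.

At $\gamma_0$ we have $D\Phi=-DU=\delta\,Du$, so the two momenta agree at time $0$ and \eqref{HS} holds on $\R$. Moreover,
\begin{equation}\label{hess}
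D^2\Phi(\gamma_0)=-D^2U(\gamma_0)-\delta^{-2}p_0\otimes p_0.
\end{equation}
For $t\geq0$, Proposition~\ref{saddle}(a) gives, along $\gamma$,
\begin{equation}\label{ode}
\dot u=-u\,\Gamma(u),\qquad\dot v=v\,\Gamma(u)-\Tr D^2u,\qquad\dot I_t=u^2\,\Gamma(u).
\end{equation}

\step2 \emph{The kernel of $Q$.} Write $Q(k)=Q_0(k)+\frac12\delta^{-2}\ip{m^k_0}{p_0}^2$. Let $k$ be smooth with bounded support in time, and let $\gamma^\eps$ be the perturbation of $\gamma$ with control $\nabla p+\eps k$. Differentiating $\ip{\gamma^\eps-\gamma}p$ and integrating over $(-\infty,0]$ gives
\[ \int\big(\ip{\gamma^\eps}{|\nabla p+\eps k|^2}-\dot I_t\big)\d t-\ip{\gamma^\eps_0-\gamma_0}{p_0}=\int\big(\eps^2\ip{\gamma^\eps}{|k|^2}-\ip{\gamma^\eps-\gamma}{F[\gamma^\eps-\gamma]\cdot\nabla p}\big)\d t. \]
We have $\gamma^\eps=\gamma+\eps m^k+O(\eps^2)$, and $\gamma$ is a minimizer in \eqref{IU}. Hence $Q_0(k)\geq0$, and this extends to all $k$ by density.

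So $Q\geq0$. As $Q$ is a compact perturbation of $|k|^2_\gamma$, it is coercive if and only if its kernel is trivial. By the formula for $\mathsf K$ in Section~\ref{seclap}, without pinning, this kernel consists of the fields $\nabla q$, where $(m,q)$ is a bounded solution of \eqref{LS} on $(-\infty,0]$ with
\[ \ip{m_0}{p_0}=0,\qquad q_0=-D^2U(\gamma_0)m_0. \]
Note that such a $q$ decays exponentially, by \eqref{decay}.

On $[0,\infty)$, since $r$ is small, \eqref{LS} is a small perturbation of the linear problem in the proof of Proposition~\ref{saddle}, taken with $\kappa=0$. It has a unique bounded solution for each $m_0$, and this solution satisfies $q_t=-D^2U(\gamma_t)m_t$. So the kernel of $Q$ is isomorphic to the space of bounded solutions on $\R$ with $\ip{m_0}{p_0}=0$. By \eqref{ode}, $\ip{\partial_t\gamma_0}{p_0}=\dot I_0\neq0$. Therefore $\gamma$ is non-degenerate if and only if $Q$ is coercive.

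\step3 \emph{Proof of (a).} We can take $n=0$ in \eqref{coer}, and we write $\Phi_t$ for the value function. Let $\gamma'\in\cM_j$ lie in the tube of $\gamma$, with control $h$. By \eqref{HJ} and \eqref{start},
\[ I(\gamma')-\Phi(\gamma'_0)=V_*+\int_{-\infty}^0\ip{\gamma'_t}{|h_t-\nabla D\Phi_t(\gamma'_t)|^2}\,\d t. \]
So $h_t=\nabla D\Phi_t(\gamma'_t)$. For $t$ near $-\infty$, the path $\gamma'$ on $[t,0]$ is thus the solution of \eqref{BVP} issued from $\gamma'_t$. It stays within $C\|\gamma'_t-\gamma_t\|$ of $\gamma$, and letting $t\to-\infty$ gives $\gamma'=\gamma$. The compact set $\cM_j$ is therefore finite, and we can arrange $\chi_\gamma(\gamma)=1$.

By \eqref{hess} and Step~2, $M_t$ is well defined. It equals $D^2\Phi_t(\gamma_t)$ for $t<0$ and $-D^2U(\gamma_t)$ for $t>0$. So \eqref{term} and \eqref{amp} give $\alpha_j=\beta_j=0$ and
\[ C_j=\sum_\gamma\frac{\dot I_0}{2\pi\delta^2}\,e^{\delta v(\gamma_0)}\exp\Big(\int_{-\infty}^0\Tr_{\gamma_\theta}M_\theta\,\d\theta\Big). \]
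For $t>0$, \eqref{ode} yields $\frac{\d}{\d t}(uv+\log|u|)=-\Gamma(u)-u\Tr D^2u=\Tr_{\gamma_t}M_t$. Hence
\[ \delta^{-1}e^{\delta v(\gamma_0)}=\lim_{t\to\infty}|u(\gamma_t)|^{-1}\exp\Big(\int_0^t\Tr_{\gamma_\theta}M_\theta\,\d\theta\Big). \]
Since $u(\gamma_t)^2\sim\dot I_t/\lambda$, we obtain \eqref{EK}.

\step4 \emph{Proof of (b).} Let $\gamma$ be degenerate, and include $O_\gamma$ in the finite cover of $\cM_j$. Let $(m,q)$ correspond to a non-zero element of the kernel of $Q$, and put $\bar z_i:=\ip{m_{t_i}}{\zeta_i}$. By \eqref{coer}, $\bar z\neq0$. The pair $(m,q)$ has no jump, so it solves the linearization of \eqref{BVP} in the direction $\bar z$. By \eqref{gradS}, $\nabla^2S(0)\bar z=0$. Since $S\geq S(0)$, the third derivative in the direction $\bar z$ vanishes too. Hence
\[ S(y\bar z+z')\leq V_*+C(y^4+|z'|^2)\qquad\text{for small }y\in\R\text{ and }z'\perp\bar z. \]
So \eqref{term} is at least a constant times $N^{1/4}e^{-NV_*}$. The other terms of the sum are non-negative, and $\alpha_j\geq1/4$.\qed

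\appendix
\section{Appendix}
\subsection*{Proof of Proposition~\ref{ex}}
(a) Let $F(x,y)=-3\sin x\cos y$. The invariant measures are proportional to $e^{3m\cos x}$, where $m=g(3m)$ and $g(y):=\int\cos x\,e^{y\cos x}\d x/\int e^{y\cos x}\d x$. The function $g$ is odd, bounded and strictly concave on $\R_+$, with $g'(0)=1/2$; see \cite{BGP}. So there are three invariant measures.

The equation is the gradient flow of a free energy, whose Hessian at $\nu$ is $f\mapsto\int f^2/\nu-3\ip f\cos^2$. At the two non-uniform measures, $3\operatorname{Var}_\nu(\cos)=3g'(3m)<1$, so the Hessian is positive definite and they are stable. At the uniform measure, $\cos$ is an eigenfunction with eigenvalue $1/2$, and the other eigenvalues are negative. The free energy is a strict Lyapunov function, so every solution converges and the unstable orbits do not return to the saddle. These orbits are exchanged by $x\mapsto x+\pi$. The equation is thus bistable.

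Under a small perturbation of a bistable kernel, the three hyperbolic equilibria persist, with neighborhoods of uniform size on which the local dynamics keeps its type. By compactness, every solution enters in bounded time either an attracting neighborhood of a stable equilibrium or an arbitrarily small ball around the saddle. In the second case, either it converges to the saddle or it leaves a fixed larger ball. If it leaves, it does so close to one of the unperturbed unstable orbits, as in Step~3 of Proposition~\ref{saddle}, and it then converges to a stable equilibrium. The two perturbed unstable orbits are close to the two unperturbed ones on bounded time intervals. So bistability is an open property.

\medskip
(b) The second marginal solves the heat equation, so the term in $b$ is $O(e^{-t})$. The first marginal is then an asymptotic pseudotrajectory of the flow of (a), and it converges to one of the three equilibria \cite[Th.~5.7 and Prop.~6.4]{Ben}. The drift converges, so the law converges to the product of this equilibrium with the uniform measure.

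At these products, the linearized operator preserves the Fourier modes in $x_2$. On the mode $0$ it is the operator of (a). On a mode $n\neq0$, the integral in $x_1$ decays at rate $n^2$. On the subspace where this integral vanishes, the operator is a linear Fokker--Planck operator minus $n^2$. So the modes $n\neq0$ are stable. The unstable orbits are those of (a) times the uniform measure, and the equation is bistable.

We next show that $V_*\to0$ as $b\to\infty$. Fix a small $\eta>0$ and let $\varsigma(t):=\eta\sin(\pi t/\eta)$. Starting from $\nu_0$, control only the second coordinate $X^2$ on $[0,\eta]$, so that its density is $(1+\varsigma(t)\cos x_2)/2\pi$. The required drift $-(\varsigma'+\varsigma)\sin x_2/(1+\varsigma\cos x_2)$ is bounded, so the action is $O(\eta)$. The first coordinate satisfies
\[ X^1_\eta=X^1_0+\sqrt2B^1_\eta+\frac b2\,Y+O(\eta),\qquad Y:=\int_0^\eta\varsigma(t)\cos X^2_t\,\d t. \]
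The variable $Y$ does not depend on $b$ and is independent of $(X^1_0,B^1)$. It has a density. Indeed, the law of $X^2$ is equivalent to that of a Brownian motion, for which the Malliavin derivative of $Y$ is almost surely non-zero. By the Riemann--Lebesgue lemma, $\Law(X^1_\eta)$ is within $O(\eta)$ of the uniform measure in $W_2$ when $b$ is large.

From time $\eta$ on, the second marginal is uniform and the term in $b$ vanishes. The construction of Lemma~\ref{control}(a), applied to $X^1$ alone, makes the first marginal uniform at a cost $O(\eta^2)$ independent of $b$. The resulting measure is not in $\cD$. Thus $V_*\leq C\eta$ for $b$ large.

Along a path that is invariant under translations in $x_2$, the term in $b$ vanishes. Such a path from $\nu_0$ to the saddle costs at least the barrier of (a), which is positive. So for $b$ large no instanton $\gamma$ is invariant. The kernel is invariant under these translations, so $(\partial_{x_2}\gamma,\partial_{x_2}p)$ is a non-zero bounded solution of \eqref{LS}. If it were a multiple of $(\partial_t\gamma,\partial_tp)$, then $\gamma$ would be periodic in time, which is impossible. So $\gamma$ is degenerate, and Theorem~\ref{th2}(b) applies.\qed

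\begin{thebibliography}{99}\small
\bibitem{AGV} V.~I. Arnold, S.~M. Gusein-Zade and A.~N. Varchenko. \emph{Singularities of Differentiable Maps, Vol.~II}. Birkh\"auser, 1988.
\bibitem{Ban} S.~Banerjee. Metastability and sharp propagation-of-chaos thresholds for mean-field interacting diffusions on the circle. arXiv:2610.08755, 2026.
\bibitem{BM} K.~Bashiri and G.~Menz. Metastability in a continuous mean-field model at low temperature and strong interaction. \emph{Stochastic Process. Appl.}, 134, 2021.
\bibitem{Ben} M.~Bena\"im. Dynamics of stochastic approximation algorithms. In \emph{S\'eminaire de Probabilit\'es XXXIII}. Springer, 1999.
\bibitem{BG} N.~Berglund and B.~Gentz. The Eyring--Kramers law for potentials with nonquadratic saddles. \emph{Markov Process. Related Fields}, 16, 2010.
\bibitem{BGP} L.~Bertini, G.~Giacomin and K.~Pakdaman. Dynamical aspects of mean field plane rotators and the Kuramoto model. \emph{J. Stat. Phys.}, 138, 2010.
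\bibitem{Bol} E.~Bolthausen. Laplace approximations for sums of independent random vectors, II. Degenerate maxima and manifolds of maxima. \emph{Probab. Theory Related Fields}, 76, 1987.
\bibitem{BLM} J.-F. Bony, D.~Le Peutrec and L.~Michel. Eyring--Kramers law for Fokker--Planck type differential operators. arXiv:2201.01660, 2022.
\bibitem{BR} F.~Bouchet and J.~Reygner. Generalisation of the Eyring--Kramers transition rate formula to irreversible diffusion processes. \emph{Ann. Henri Poincar\'e}, 17, 2016.
\bibitem{BEGK} A.~Bovier, M.~Eckhoff, V.~Gayrard and M.~Klein. Metastability in reversible diffusion processes I. \emph{J. Eur. Math. Soc.}, 6, 2004.
\bibitem{BDF} A.~Budhiraja, P.~Dupuis and M.~Fischer. Large deviation properties of weakly interacting processes via weak convergence methods. \emph{Ann. Probab.}, 40, 2012.
\bibitem{CS} P.~Cardaliaguet and P.~E. Souganidis. Regularity of the value function and quantitative propagation of chaos for mean field control problems. arXiv:2204.01314, 2022.
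\bibitem{CC} S.~Chan-Ashing and Q.~Cormier. Metastable confinement of particle systems near linearly stable McKean--Vlasov equilibria. arXiv:2610.13655, 2026.
\bibitem{Cor} Q.~Cormier. On the stability of the invariant probability measures of McKean--Vlasov equations. arXiv preprint, 2022.
\bibitem{DG86} D.~A. Dawson and J.~G\"artner. Large deviations and tunnelling for particle systems with mean field interaction. \emph{C. R. Math. Rep. Acad. Sci. Canada}, 8, 1986.
\bibitem{DG87} D.~A. Dawson and J.~G\"artner. Large deviations from the McKean--Vlasov limit for weakly interacting diffusions. \emph{Stochastics}, 20, 1987.
\bibitem{FJ} W.~H. Fleming and M.~R. James. Asymptotic series and exit time probabilities. \emph{Ann. Probab.}, 20, 1992.
\bibitem{FW} M.~I. Freidlin and A.~D. Wentzell. \emph{Random Perturbations of Dynamical Systems}. Third edition, Springer, 2012.
\bibitem{GSV} T.~Grafke, T.~Sch\"afer and E.~Vanden-Eijnden. Sharp asymptotic estimates for expectations, probabilities, and mean first passage times in stochastic systems with small noise. arXiv:2103.04837, 2021.
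\bibitem{Hen} D.~Henry. \emph{Geometric Theory of Semilinear Parabolic Equations}. Lecture Notes in Math. 840, Springer, 1981.
\bibitem{LS} J.~Lee and I.~Seo. Non-reversible metastable diffusions with Gibbs invariant measure I: Eyring--Kramers formula. \emph{Probab. Theory Related Fields}, 182, 2022.
\bibitem{Lin} S.~Lin. Ideal-theoretic strategies for asymptotic approximation of marginal likelihood integrals. arXiv:1003.5338.
\bibitem{MS} R.~S. Maier and D.~L. Stein. A scaling theory of bifurcations in the symmetric weak-noise escape problem. \emph{J. Stat. Phys.}, 83, 1996.
\bibitem{Mon} P.~Monmarch\'e. Long-time propagation of chaos and exit times for metastable mean-field particle systems. arXiv:2503.00157, 2025.
\bibitem{Nec} B.~Nectoux. The Eyring--Kramers formula for non-Gibbsian diffusions in a double-well potential. arXiv:2612.22087, 2026.
\bibitem{SGG} T.~Schorlepp, T.~Grafke and R.~Grauer. Symmetries and zero modes in sample path large deviations. arXiv:2208.08413, 2022.
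\bibitem{Tre} D.~Trevisan. Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients. \emph{Electron. J. Probab.}, 21, 2016.
\bibitem{WZ} Y.~Wang and L.~Zhu. An Eyring--Kramers formula for singular wells. arXiv:2611.14603, 2026.
\end{thebibliography}
\end{document}
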